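\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}

\title[A Stam inequality for sumsets]{A Stam inequality for sumsets in locally compact abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B30; Secondary 28A05, 94A17}

\begin{abstract}
Pl\"unnecke's inequality rests on the fact that the magnification ratio $\kappa_B(A)=\inf_{X\subset A}\mu(X+B)/\mu(X)$ does not increase when a set is added to $A$. We show that this ratio obeys a stronger law, analogous to Stam's inequality for Fisher information: in every locally compact abelian group, $1/(\kappa_B-1)$ is superadditive under the operation $(A_1,A_2)\mapsto A_1+A_2+B$. This inequality is sharp. It yields a Pl\"unnecke-Ruzsa inequality in which the ratio $K$ is replaced by $1+(K-1)/h$, for any $h\geq 1$. We deduce that a single slow step in the growth of iterated sumsets forces polynomial growth, of optimal degree, at all larger scales: if $0<\mu(mA)\leq(1+d/m)\,\mu((m-1)A)$, then $\mu(nA)\leq(13n/k)^d\mu(kA)$ for all $n\geq k\geq m$. The results extend to conjugation-invariant sets in compact or discrete groups. We also answer a question of Candela, Gonz\'alez-S\'anchez and de Roton on sums of Borel sets.
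\end{abstract}
\maketitle

\section{Introduction}
\noindent Most estimates for iterated sumsets go back to the following theorem of Pl\"unnecke \cite{Plun} and Ruzsa \cite{Ruz}.

\begin{theorem}\label{thm:PR}
If finite non-empty sets $A,B$ in an abelian group satisfy $|A+B|\leq K|A|$, then $|mB-nB|\leq K^{m+n}|A|$ for all integers $m,n\geq 0$.
\end{theorem}

\noindent A short proof was found by Petridis \cite{Pet}, and an entropic one can be found in \cite{NNZ}. Candela, Gonz\'alez-S\'anchez and de Roton \cite{CGR} proved the analogous result for Haar measure on compact abelian groups.

The proofs of Pl\"unnecke and Petridis find a subset of $A$ that grows by a factor at most $K$ for each copy of $B$ added to it. In the standard examples, such as boxes and simplices, this factor does not stay at $K$. Its excess over $1$ decays like $1/h$ after $h$ additions. In this paper we prove that a decay of this kind always takes place, and we determine its exact rate. The results are new for finite sets as well as for Haar measure.

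Let $G$ be a locally compact (Hausdorff) abelian group with Haar measure $\mu$. The main cases to keep in mind are discrete groups with the counting measure, and compact groups. For compact sets $A,B\subset G$ with $\mu(A)>0$ and $B\neq\emptyset$, the \emph{magnification ratio} is
\[
\kappa_B(A)=\inf\Big\{\frac{\mu(X+B)}{\mu(X)}\;:\;X\subset A\text{ compact},\ \mu(X)>0\Big\}\;\geq 1.
\]
Our main result is the following, in which $1/0$ is read as $\infty$.

\begin{theorem}\label{thm:main}
Let $A_1,A_2,B$ be non-empty compact subsets of $G$, with $A_1,A_2$ of positive measure. Then
\begin{equation}\label{eq:main}
\frac{1}{\kappa_B(A_1+A_2+B)-1}\;\geq\;\frac{1}{\kappa_B(A_1)-1}+\frac{1}{\kappa_B(A_2)-1}.
\end{equation}
\end{theorem}

\noindent For finite sets, Petridis's lemma \cite{Pet} gives \eqref{eq:main} with the maximum of the two terms on the right in place of their sum. The gain leads to the next result, whose case $h=1$ is the Pl\"unnecke-Ruzsa inequality. (We set $0B=\{0\}$.)

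\begin{theorem}\label{thm:decay}
Let $A,B\subset G$ be compact sets with $0<\mu(A+B)\leq K\mu(A)$. Then for all integers $h\geq 1$ and $m,n\geq 0$ we have
\[
\mu(mB-nB)\leq\Big(1+\frac{K-1}{h}\Big)^{m+n}\mu\big(hA+(h-1)B\big).
\]
\end{theorem}

Our main application concerns the sumsets of a single set. The simplex $\Sigma_d=\{0,e_1,\dots,e_d\}\subset\mb{Z}^d$ satisfies $|m\Sigma_d|=(1+\frac dm)\,|(m-1)\Sigma_d|$ for every $m$. We show that if a set grows no faster than $\Sigma_d$ at \emph{one} step, then its growth is at most $d$-dimensional from that step on.

\begin{theorem}\label{thm:growth}
Let $A\subset G$ be compact, let $d\geq 0$ be real, and suppose that
\[
0<\mu(mA)\leq\Big(1+\frac dm\Big)\,\mu\big((m-1)A\big)
\]
for some integer $m\geq 2$. Then for all integers $n\geq k\geq m$ we have
\begin{equation}\label{eq:growth}
\mu(nA)\leq\Big(\frac{13\,n}{k}\Big)^{d}\mu(kA).
\end{equation}
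The same bound holds for $\mu(aA-bA)$ whenever $a,b\geq 0$ and $a+b\leq n$.
\end{theorem}

\begin{corollary}\label{cor:doubling}
Let $A\subset G$ be compact, with $0<\mu(2mA)\leq K\mu(mA)$ for some $m\geq 1$. Define $d\geq 0$ by $\prod_{j=m+1}^{2m}(1+\frac dj)=K$. Then \eqref{eq:growth} holds for all $n\geq k\geq 2m$. If moreover $m\geq\log_2K$, then $d\leq 2\log_2K$ and
\[
\mu(2kA)\leq K^{10}\mu(kA)\qquad\text{for all }k\geq 2m.
\]
\end{corollary}

\noindent Here $d=2K-2$ when $m=1$, and $d\to\log_2K$ as $m\to\infty$.

Let us compare these statements with earlier work. For $m=1$, polynomial growth of degree $O(K^2)$ follows from covering arguments \cite{GR}, and degree $K\log^{O(1)}(2K)$ follows from Sanders's version of Freiman's theorem \cite{San}. Breuillard and Tointon \cite{BT} proved, for finite symmetric sets in arbitrary groups, that doubling at one scale implies doubling at all larger scales. Much finer descriptions of the growth were then given by Tao \cite{Tao-poly} and by Tessera and Tointon \cite{TT}. These works use the structure theory of approximate groups, and they assume that the scale is sufficiently large in terms of the growth parameter. Theorem \ref{thm:growth} has no such assumption, and its constant is absolute. It is also related to Macaulay's theorem on Hilbert functions, which was applied to sumsets in \cite{EM}. That theorem bounds later growth in terms of the cardinality $|mA|$, whereas Theorem \ref{thm:growth} needs only a ratio of two consecutive terms.

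The model for \eqref{eq:main} is Stam's inequality \cite{Stam}, which says that the reciprocal of Fisher information is superadditive under convolution. An integer-valued version was given by Kagan \cite{Kag}. Dembo, Cover and Thomas \cite{DCT} proposed the superadditivity of the ratio of volume to surface area as an analogue for sets, but this fails even for convex bodies \cite{FGM}. In Theorem \ref{thm:main} the ratio is optimized over subsets. In this respect it is closer to the Brunn-Minkowski inequality for the first Dirichlet eigenvalue in $\mb{R}^d$ \cite{BL}, although in a general group we have neither dilations nor convexity. Our proof borrows two classical ideas: Blachman's derivation of Stam's inequality from the Cauchy-Schwarz inequality \cite{Bla}, and Sinkhorn's iterative scaling of matrices \cite{Sink}.

The simplex shows that Theorem \ref{thm:main} is sharp. Let $B=\Sigma_d$, and identify $(a-1)B$ with the set of $x\in\mb{Z}_{\geq 0}^{d+1}$ having coordinate sum $a-1$. Given $X\subset(a-1)B$, let each $x\in X$ send a mass $x_i+1$ to $x+e_i$, for $0\leq i\leq d$. Each point of $X$ sends $a+d$ in total, and each point of $X+B$ receives at most $a$, with equality if $X=(a-1)B$. Hence $\kappa_B((a-1)B)=1+d/a$. It follows that \eqref{eq:main} is an equality for $A_i=(a_i-1)B$, and that the summand $B$ on its left side cannot be omitted. Every pair of rational magnification ratios greater than $1$ arises in this way. The simplex also shows that, when $d$ is an integer, the exponent in Theorem \ref{thm:growth} and Corollary \ref{cor:doubling} is optimal for every $m$. Taking $d/m$ large, we see that a bound $K^{O(1)}$ as in the corollary requires $m$ to be at least a constant multiple of $\log K$.

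In Section \ref{sec:functions} we prove a version of Theorem \ref{thm:main} for functions. In Section \ref{sec:sets} we pass from functions to sets, obtaining Theorems \ref{thm:main} and \ref{thm:decay}. Section \ref{sec:growth} contains the applications to growth. Section \ref{sec:further} treats non-abelian groups and non-compact sets. There we also answer the closing question of \cite{CGR}; see Theorem \ref{thm:Borel}.

\section{The case of functions}\label{sec:functions}
\noindent Fix a non-empty open set $V\subset G$ with compact closure. By a \emph{weight} we mean a bounded Borel function $f:G\to[0,\infty)$ that vanishes outside a compact set and has positive integral. We write
\[
f*g(z)=\int_G f(z-y)\,g(y)\ud y,\qquad Tf=f*1_V,\qquad S(f)=\{x:f(x)>0\}.
\]
A convolution of two weights is a continuous weight. If $f,g$ are continuous weights, then $S(f)$ is open, $S(f*g)=S(f)+S(g)$, and $S(Tf)=S(f)+V$.

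We use the conventions $0/0=0$ and $t/0=\infty$ for $t>0$. With these, the Cauchy-Schwarz inequality gives, for all non-negative integrable functions $F,R$,
\begin{equation}\label{eq:CS}
\frac{\big(\int F\big)^2}{\int R}\;\leq\;\int\frac{F^2}{R}.
\end{equation}
The following quantity will play the role of Fisher information.

\begin{defn}
For a weight $f$ and $x\in G$, let
\[
I_f(x)=\int_V\frac{f(x)}{Tf(x+b)}\ud b.
\]
We say that $f$ is \emph{$K$-regular} if $I_f\leq K$ almost everywhere.
\end{defn}

\begin{lemma}\label{lem:support}
For every weight $f$ we have $\int_G I_f\ud\mu=\mu(S(Tf))$. In particular, if $f$ is $K$-regular then $\mu(S(Tf))\leq K\mu(S(f))$.
\end{lemma}

\begin{proof}
Substituting $y=x+b$ gives $\int_G I_f\ud\mu=\int_G\int_V\frac{f(y-b)}{Tf(y)}\ud b\ud y$. If $Tf(y)>0$, the inner integral is $1$. If $Tf(y)=0$, then $f(y-b)=0$ for almost every $b\in V$, so the inner integral is $0$. The last claim follows because $I_f$ vanishes outside $S(f)$.
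\end{proof}

The next result is the core of the paper.

\begin{theorem}\label{thm:functions}
Let $f_1,f_2$ be weights, and suppose that $f_2$ is $K_2$-regular.
\begin{enumerate}
\item[(i)] The weight $f_1*f_2$ is $K_2$-regular.
\item[(ii)] If also $f_1$ is $K_1$-regular, then for every $\lambda\in(0,1)$ the weight $f_1*f_2*1_V$ is $K$-regular, where
\[
K=1+\lambda^2(K_1-1)+(1-\lambda)^2(K_2-1).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g_i=Tf_i$ and fix $z\in G$.

(i) Let $f=f_1*f_2$. We have $Tf(z+b)=\int_G f_1(z-x)\,g_2(x+b)\ud x$, so \eqref{eq:CS} gives
\[
\frac{f(z)^2}{Tf(z+b)}\leq\int_G f_1(z-x)f_2(x)\,\frac{f_2(x)}{g_2(x+b)}\ud x.
\]
Integrating over $b\in V$, we obtain $f(z)I_f(z)\leq K_2f(z)$, whence $I_f(z)\leq K_2$.

(ii) Let $f=f_1*f_2*1_V$. The point is that $f$ can be written in two ways, as $f_1*g_2$ and as $g_1*f_2$, while $Tf=g_1*g_2$. For $b\in V$ and $y\in G$, define
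\begin{gather*}
P(y)=f_1(z-y)\,g_2(y),\qquad Q_b(y)=g_1(z+b-y)\,f_2(y-b),\\
R_b(y)=g_1(z+b-y)\,g_2(y).
\end{gather*}
Then $\int P=\int Q_b=f(z)$ and $\int R_b=Tf(z+b)$. By \eqref{eq:CS},
\begin{equation}\label{eq:mix}
f(z)I_f(z)=\int_V\frac{f(z)^2}{Tf(z+b)}\ud b\;\leq\;\int_V\int_G\frac{\big(\lambda P(y)+(1-\lambda)Q_b(y)\big)^2}{R_b(y)}\ud y\ud b.
\end{equation}
The last integrand is at most
\[
\lambda^2\,\frac{P(y)^2}{R_b(y)}+(1-\lambda)^2\,\frac{Q_b(y)^2}{R_b(y)}+2\lambda(1-\lambda)\,f_1(z-y)f_2(y-b).
\]
Indeed, equality holds if $R_b(y)>0$. If $R_b(y)=0$, then either the integrand is $0$ or one of the first two terms is infinite. We now integrate the three terms. For the first one, we have
\begin{equation}\label{eq:first}
\int_V\int_G\frac{P(y)^2}{R_b(y)}\ud y\ud b=\int_G P(y)\,I_{f_1}(z-y)\ud y\leq K_1f(z).
\end{equation}
For the second one, substituting $y=x+b$ gives
\[
\int_V\int_G\frac{Q_b(y)^2}{R_b(y)}\ud y\ud b=\int_G g_1(z-x)f_2(x)\,I_{f_2}(x)\ud x\leq K_2f(z).
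\]
The third one can be computed exactly:
\[
\int_V\int_G f_1(z-y)f_2(y-b)\ud y\ud b=f_1*g_2(z)=f(z).
\]
By \eqref{eq:mix}, it follows that $I_f(z)\leq\lambda^2K_1+(1-\lambda)^2K_2+2\lambda(1-\lambda)=K$.
\end{proof}

\section{Extension to compact sets}\label{sec:sets}
\noindent To apply Theorem \ref{thm:functions}, we must turn a bound on the measure of a sumset into a pointwise bound on $I_f$ for some weight $f$. We do this by a truncated form of Sinkhorn's iteration. The set $V$ is still as in Section \ref{sec:functions}.

\begin{lemma}\label{lem:scaling}
Let $A\subset G$ be compact, with $\mu(A+V)<K\mu(A)$. Then there is a $K$-regular weight $f\leq 1_A$ such that $\int_G f\ud\mu\geq\mu(A)-\mu(A+V)/K$.
\end{lemma}

\begin{proof}
Let $f_0=1_A$, and define recursively
\[
W_k(x)=\int_V\frac{\ud b}{Tf_k(x+b)}\in(0,\infty],\qquad f_{k+1}(x)=1_A(x)\min\Big(1,\frac{K}{W_k(x)}\Big).
\]
The map $f_k\mapsto f_{k+1}$ preserves the pointwise order, and $f_1\leq f_0$. Hence $f_k$ decreases to a Borel function $f$.

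We claim that each $f_k$ is positive almost everywhere on $A$. Suppose this holds for $k$. On $S(f_k)$ we have $I_{f_k}=f_kW_k$, and this function is integrable by Lemma \ref{lem:support}. So $W_k$ is finite almost everywhere on $A$, and the claim holds for $k+1$.

For almost every $x\in A$ with $f_{k+1}(x)<1$, we therefore have $I_{f_k}(x)\geq f_{k+1}(x)W_k(x)=K$. By Lemma \ref{lem:support},
\[
K\,\mu\big(\{x\in A:f_{k+1}(x)<1\}\big)\leq\mu(S(Tf_k))\leq\mu(A+V).
\]
Letting $k\to\infty$, we find that $f=1$ on a set of measure at least $\mu(A)-\mu(A+V)/K>0$. Thus $f$ is a weight with the required integral.

Finally, for $x\in S(f)$ we have $f(x)W_k(x)\leq f_{k+1}(x)W_k(x)\leq K$ for every $k$. Since $Tf_k$ decreases pointwise to $Tf$, monotone convergence gives $I_f(x)\leq K$.
\end{proof}

From now on, $U$ denotes an open neighbourhood of $0$ with compact closure. By outer regularity of $\mu$, for every compact set $C$ and every $j\geq 1$ we have
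\begin{equation}\label{eq:shrink}
\mu(C+jU)\to\mu(C)\quad\text{as $U$ shrinks to }\{0\}.
\end{equation}
(If $G$ is discrete, one can take $U=\{0\}$ throughout.)

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $K_i>\kappa_B(A_i)$ for $i=1,2$, and define $K$ by $\frac1{K-1}=\frac1{K_1-1}+\frac1{K_2-1}$. Let $E=A_1+A_2+B$. It suffices to show that $\kappa_B(E)\leq K$.

Choose compact sets $A_i'\subset A_i$ with $\mu(A_i'+B)<K_i\,\mu(A_i')$, and let $V=B+U$. By \eqref{eq:shrink} and Lemma \ref{lem:scaling}, there is $\delta>0$ such that for every sufficiently small $U$ there are $K_i$-regular weights $f_i\leq 1_{A_i'}$ with $\int f_i\geq\delta$. By Theorem \ref{thm:functions} (ii) with $\lambda=\frac{K-1}{K_1-1}$, the continuous weight $f=f_1*f_2*1_V$ is $K$-regular. Let $Z=S(f)$. This is an open subset of $E+U$, and by Lemma \ref{lem:support} we have
\[
\mu(Z+B)\leq\mu(Z+V)\leq K\mu(Z).
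\]
Since $\sup f\leq\int Tf_2$ and $\int f\geq\delta\int Tf_2$, we also have $\mu(Z)\geq\delta$.

Let $\eta=\mu((E+U)\setminus E)$, which is less than $\delta$ for small $U$. Then $\mu(Z\cap E)\geq(1-\eta/\delta)\mu(Z)$. Approximating $Z\cap E$ from inside by compact sets, we obtain $\kappa_B(E)\leq K/(1-\eta/\delta)$. As $U$ shrinks we have $\eta\to0$, and the theorem follows.
\end{proof}

For the remaining results we need one subset that serves for all $h$ at once.

\begin{proposition}\label{prop:X}
Let $A\subset G$ be compact, with $\mu(A+V)<K\mu(A)$. Then for every $U$ there is a non-empty open set $X\subset U+A$ such that the sets $Z_h=hX+(h-1)V$ satisfy, for all $h\geq 1$ and $m,n\geq 0$,
\begin{align}
\mu(Z_h+nV)&\leq\Big(1+\frac{K-1}{h}\Big)^{n}\mu(Z_h),\label{eq:Z1}\\
\mu(mV-nV)&\leq\Big(1+\frac{K-1}{h}\Big)^{m+n}\mu(Z_h).\label{eq:Z2}
\end{align}
\end{proposition}

\begin{proof}
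Write $K_h=1+\frac{K-1}{h}$. Let $f$ be given by Lemma \ref{lem:scaling}, and define
\[
F_1=1_U*f,\qquad F_{h+1}=F_1*F_h*1_V,\qquad X=S(F_1).
\]
Each $F_h$ is a continuous weight, and $S(F_h)=Z_h$. By Theorem \ref{thm:functions} (i), $F_1$ is $K$-regular. For $\lambda=\frac1{h+1}$ we have $\lambda^2+\frac{(1-\lambda)^2}{h}=\frac1{h+1}$, so part (ii) shows by induction that $F_h$ is $K_h$-regular. By part (i) again, $T^jF_h$ is $K_h$-regular for every $j\geq0$. Since $S(T^jF_h)=Z_h+jV$, Lemma \ref{lem:support} gives $\mu(Z_h+(j+1)V)\leq K_h\,\mu(Z_h+jV)$, and \eqref{eq:Z1} follows.

For \eqref{eq:Z2} we use the usual proof of Ruzsa's triangle inequality. If $v\in mV$ and $v'\in nV$, then $v-v'=(v+z)-(v'+z)$ for every $z\in Z_h$. Hence $1_{mV+Z_h}*1_{-(nV+Z_h)}\geq\mu(Z_h)$ on $mV-nV$. Integrating, we get
\[
\mu(Z_h)\,\mu(mV-nV)\leq\mu(Z_h+mV)\,\mu(Z_h+nV)\leq K_h^{m+n}\mu(Z_h)^2.\qedhere
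\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Fix $K'>K$ and let $V=B+U$. For small $U$ we have $\mu(A+V)<K'\mu(A)$, so Proposition \ref{prop:X} applies with $K'$. We have $mB-nB\subset mV-nV$ and $Z_h\subset hA+(h-1)B+(2h-1)U$. The theorem follows from \eqref{eq:Z2} by letting $U$ shrink and then letting $K'\to K$.
\end{proof}

\section{Application to the growth of iterated sumsets}\label{sec:growth}
\noindent When the set $X$ in Proposition \ref{prop:X} lies in an iterated sumset of $V$, inequality \eqref{eq:Z1} also bounds $\mu(Z_{h+1})$ in terms of $\mu(Z_h)$. This is what gives the optimal exponent.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Fix $d'>d$ and let $V=A+U$. For small $U$, we can apply Proposition \ref{prop:X} to the set $(m-1)A$ with $K=1+d'/m$. As $m\geq2$, we have $X\subset U+(m-1)A\subset(m-1)V$. Therefore
\[
Z_h\subset(hm-1)V\qquad\text{and}\qquad Z_{h+1}=Z_h+X+V\subset Z_h+mV.
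\]
By \eqref{eq:Z1}, for every $h\geq1$ we then have
\begin{equation}\label{eq:step}
\mu(Z_{h+1})\leq\Big(1+\frac{d'}{hm}\Big)^m\mu(Z_h)\leq e^{d'/h}\mu(Z_h).
\end{equation}
Let $p=\lfloor k/m\rfloor$ and $q=\lceil n/m\rceil$, so that $1\leq p\leq q$. A translate of $Z_p$ lies in $kV$, so $\mu(Z_p)\leq\mu(kV)$. For $a+b\leq n$, inequalities \eqref{eq:Z2} and \eqref{eq:step} give
\[
\mu(aA-bA)\leq\Big(1+\frac{d'}{qm}\Big)^n\mu(Z_q)\leq\exp\Big(d'+d'\sum_{h=p}^{q-1}\frac1h\Big)\,\mu(kV).
\]
The terms with $h\leq p+1$ contribute at most $\frac32$ to the sum. The other terms, if there are any, contribute at most $\log\frac{q-1}{p+1}\leq\log\frac nk$. Since $e^{5/2}<13$, we obtain $\mu(aA-bA)\leq(13n/k)^{d'}\mu(kA+kU)$. It remains to let $U$ shrink and then let $d'\to d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:doubling}]
The product of the ratios $\mu(jA)/\mu((j-1)A)$ over $m<j\leq 2m$ is at most $K$. By definition of $d$, one of these ratios is at most $1+d/j$, and we apply Theorem \ref{thm:growth} at this step.

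Since $(1+\frac d{2m})^m\leq K$, we have $d\leq 2m(K^{1/m}-1)$. If $m\geq\log_2K$, then the inequality $2^t\leq1+t$ for $t\in[0,1]$ gives $d\leq2\log_2K$. Taking $n=2k$ in \eqref{eq:growth} and noting that $26^{2\log_2K}\leq K^{10}$, we obtain the last claim.
\end{proof}

\begin{remark}
For a compact set with $0<\mu(2A)\leq K\mu(A)$, we can use the first inequality in \eqref{eq:step} with $m=2$ and $d'\to 2K-2$. Since $Z_1\subset U+A$ and $Z_{n+1}$ contains a translate of $nA$, this gives, for every $n\geq1$,
\[
\mu(nA)\leq\prod_{h=1}^n\Big(1+\frac{K-1}{h}\Big)^2\mu(A)=\binom{K+n-1}{n}^2\mu(A).
\]
\end{remark}

\section{On extensions to other groups and other classes of sets}\label{sec:further}

\subsection{Conjugation-invariant sets in non-abelian groups}
Theorem \ref{thm:growth} fails for general subsets of non-abelian groups. For instance, if $H$ is a finite group and $x$ generates the second factor of the free product $H*\mb{Z}$, then $A=H\cup\{x\}$ satisfies $|A^2|\leq3|A|$ and $|A^3|\geq|H|^2$. However, our arguments need only the repeated summand to be invariant under conjugation. We keep the additive notation.

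\begin{theorem}\label{thm:normal}
Let $G$ be a compact or discrete group, not necessarily abelian. Then Theorems \ref{thm:main} and \ref{thm:decay} hold in $G$ if $B$ is conjugation-invariant. Theorem \ref{thm:growth} and Corollary \ref{cor:doubling} hold in $G$ if $A$ is conjugation-invariant.
\end{theorem}

\begin{proof}
The measure $\mu$ is invariant under left and right translations and under inversion, and $G$ has a basis of conjugation-invariant open neighbourhoods of the identity. Taking $U$ in this basis, the set $V$ is conjugation-invariant in each of the proofs above. Consequently $U$, $V$ and the invariant summand commute with every subset of $G$, and $1_V$ commutes with every weight under convolution. This justifies all the rearrangements of sumsets and convolutions that we made. The integrals were written in an order that is valid without commutativity. The only one that needs a further comment is \eqref{eq:first}, where we used that
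\[
\int_V\frac{f_1(z-y)}{g_1(z+b-y)}\ud b=I_{f_1}(z-y).
\]
This still holds, because $z+b-y=(z-y)+(y+b-y)$ and the map $b\mapsto y+b-y$ preserves both $V$ and $\mu$.
\end{proof}

\subsection{Larger classes of Haar measurable sets}
Let $G$ now be a compact abelian group. As recalled in \cite{CGR}, the $K$-analytic subsets of $G$ are Haar measurable, and their class is closed under sums and differences. Lemma 4.3 of that paper states that for such a set $B$, and for $m,n\geq0$, the measure $\mu(mB-nB)$ is the supremum of $\mu(mD-nD)$ over compact sets $D\subset B$.

It follows that Theorems \ref{thm:decay} and \ref{thm:growth} hold for $K$-analytic sets. For the former, we apply it to non-empty compact sets $E\subset A$ and $D\subset B$ with $\mu(E)\to\mu(A)$ and $\mu(mD-nD)\to\mu(mB-nB)$. For the latter, we apply it to compact sets $D\subset A$ with $\mu((m-1)D)\to\mu((m-1)A)$ and $\mu(aD-bD)\to\mu(aA-bA)$. In both cases the hypothesis holds with a constant that tends to the original one. The main theorem of \cite{CGR} is then the case $h=1$ of Theorem \ref{thm:decay}.

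At the end of \cite{CGR} it is asked whether, in every compact abelian group, the Borel sets belong to some class of Haar measurable sets that is closed under addition. The answer is as follows.

\begin{theorem}\label{thm:Borel}
A compact abelian group $G$ admits such a class if and only if it is metrizable. If $G$ is not metrizable, then it contains a Borel set and a closed subgroup whose sum is not Haar measurable.
\end{theorem}

\begin{proof}
If $G$ is metrizable, the analytic sets form such a class. Suppose then that $G$ is not metrizable, so that $\widehat G$ is uncountable. A maximal independent family of elements of prime or infinite order in $\widehat G$ is uncountable, since $\widehat G$ embeds in the divisible hull of the subgroup that this family generates. By duality, $G$ maps onto a product of $\omega_1$ non-trivial compact groups. Regrouping the factors, we get a continuous surjective homomorphism
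\[
\phi:G\to H\times N,\qquad H=\prod_{\xi<\omega_1}H_\xi,\qquad N=\prod_{\xi<\omega_1}N_\xi,
\]
where all the $H_\xi$ and $N_\xi$ are infinite compact groups.

For each $\xi$, choose $e_\xi\in N$ that is non-zero exactly in coordinate $\xi$. The set $D=\{e_\xi:\xi<\omega_1\}$ is discrete, and $D\cup\{0\}$ is compact. The set
\[
C=\{(x,e_\xi):\xi<\omega_1,\ x\in H,\ x_\xi=0\}
\]
is closed in $H\times D$, so it is Borel. Let $\pi:G\to H$ be the first component of $\phi$. Then
\[
\phi^{-1}(C)+\ker\pi=\pi^{-1}(E),\qquad\text{where }E=\{x\in H:x_\xi=0\text{ for some }\xi\}.
\]

Suppose that $\pi^{-1}(E)$ is measurable. Then this set or its complement contains a compact set of positive measure. Applying $\pi$, we get a compact set $F\subset H$ of positive measure that lies either in $E$ or in $H\setminus E$. By outer regularity and compactness, $F$ can be approximated in measure from outside by open sets depending on finitely many coordinates. Hence $F$ differs by a null set from a Borel set depending only on a countable set $J$ of coordinates. By Fubini's theorem, there is a positive-measure set of points $u\in\prod_{\xi\in J}H_\xi$ for which the section $\{v:(u,v)\in F\}$ has full measure in $\prod_{\xi\notin J}H_\xi$. Such a section is closed, so it is the whole of this group. Points are null in each $H_\xi$ and $J$ is countable, so we can choose such a $u$ with no zero coordinate. Then $F$ contains the point $(u,0)$, which is in $E$. It also contains a point $(u,v)$ with no zero coordinate, which is not in $E$. This is a contradiction.
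\end{proof}

We close with a question on Theorem \ref{thm:PR} itself. Theorem \ref{thm:decay} lowers the base $K$ at the cost of replacing $A$ by a larger set. We do not know whether the base can be lowered at no such cost when $K$ is fixed and $n$ is large.

\begin{question}
Given $K>1$, what is the infimum of the numbers $\rho$ for which there is a constant $C$ such that $|nB|\leq C\rho^n|A|$ for all $n$ and all finite non-empty subsets $A,B$ of abelian groups with $|A+B|\leq K|A|$? Is it less than $K$?
\end{question}

\end{document}
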